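\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Thin Bases from Random Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subset $S$ of a group $G$ of order $N$ is a basis of order $d$ if every element of $G$ is a product of $d$ elements of $S$. When $G$ is abelian and $d$ is fixed, counting forces $|S|^d\ge(1-o(1))d!N$.

We show that every sufficiently large abelian group has a basis of order $d$ with $|S|^d\le Cd^4\,d!N$, where $C$ is absolute. The best constant in Rohrbach's problem for large abelian groups is therefore $d/\e+\Theta(\log d)$. The same method determines, up to a factor $O(d\log d)$, the leading coefficients in the postage stamp problem with $d$ stamps and in the degree--diameter problem for circulant graphs of diameter $d$. It also gives binary linear codes of every large length with covering radius at most $r$ and density $O(r\log r)$. In each case the gap was previously exponential.

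Finally, we show that every finite group has a basis of order $d$ and size at most $CdN^{1/d}$. This answers a question asked by Rohrbach in 1937.
\end{abstract}

\maketitle

\section{Introduction}

Recall that a subset $S$ of a finite group $G$ is a \emph{basis of order $d$} if every element of $G$ can be written as $s_1\cdots s_d$ with $s_1,\ldots,s_d\in S$. The Cayley graph of $G$ with respect to such a set has diameter at most $d$. If $G$ has order $N$, then clearly $|S|\ge N^{1/d}$. If $G$ is abelian, then a product depends only on the multiset of its factors, so $\binom{|S|+d-1}{d}\ge N$ and
\begin{equation}\label{eq:count}
|S|\ge (d!N)^{1/d}-d.
\end{equation}
In the abelian case we call $|S|^d/(d!N)$ the \emph{density} of the basis. For large $N$, this is roughly the average number of representations of an element.

Rohrbach~\cite{Roh1,Roh2} asked whether for each $d$ there is a constant $c(d)$ such that every group of order $N$ has a basis of order $d$ and size at most $c(d)N^{1/d}$. Such bases are called thin. In a cyclic group, expansion into $d$ digits gives a basis of size about $dN^{1/d}$. Jia found thin bases in abelian and in nilpotent groups~\cite{Jia1,Jia2}, and Kozma and Lev~\cite{KL2} found them in solvable and in alternating groups. For arbitrary groups, the case $d=2$ was settled by Finkelstein, Kleitman and Leighton~\cite{FKL} and by Kozma and Lev~\cite{KL1}. For $d\ge3$, Nathanson~\cite{Nat} proved a bound of order $(N\log N)^{1/d}$, and we know of no general bound of smaller order.

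Even for cyclic groups, the growth of the best constant has been open. The digit construction gives $d$, while \eqref{eq:count} gives about $d/\e$. In terms of density, this is the exponential gap between $d^d/d!$ and $1$. The same gap appears in three well-known extremal problems.

The first is the postage stamp problem, which also goes back to~\cite{Roh1}. It asks for the largest $n=n(d,k)$ for which there are $k$ positive integers such that each of $1,\ldots,n$ is a sum of at most $d$ of them, with repetitions allowed. The second is the degree--diameter problem for circulant graphs. It asks for the largest order $m(d,k)$ of a Cayley graph of a cyclic group with degree at most $k$ and diameter at most $d$. Both numbers are at most $\binom{k+d}{d}$. For fixed $d$ and $k\to\infty$, the best constructions known to us combine optimised examples for a few small values of $d$; see Mrose~\cite{Mrose} and Bevan, Erskine and Lewis~\cite{BEL}. They give lower bounds of the form $(ck/d)^d$ with $c$ well below $\e$. For instance, \cite{BEL} obtains $c\approx1.2$ for circulant graphs of large diameter.

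The third problem concerns covering codes. A linear code of length $n$ and codimension $m$ over $\F_q$ has covering radius at most $r$ if every vector of $\F_q^m$ is a linear combination of at most $r$ columns of its parity check matrix. Its density at radius $r$ is $q^{-m}\sum_{i\le r}\binom ni(q-1)^i$. Let $f(r)$ be the least limiting density of a sequence of binary linear codes with covering radius at most $r$ and lengths tending to infinity. Green~\cite[Problem~40]{Green} asks about the growth of $f(r)$, and records the bound $f(r)\le r^r/r!$ given by direct sums of Hamming codes. Better codes are known for small radii (see~\cite{CHLL,Dav,DGMP}), but we know of no subexponential bound on $f(r)$. For codes which need not be linear, Krivelevich, Sudakov and Vu~\cite{KSV} achieved density $O(r\log r)$.

Random sets fall short for a different reason. Christofides, Markstr\"om and Savvidou~\cite{CMS}, extending the case $d=2$ treated in~\cite{CM}, located the threshold for a random Cayley graph to have diameter at most $d$; see also~\cite{Zhi}. In cyclic groups and in $\Z_2^n$, the threshold occurs at density about $\log N$. So a random set loses nothing exponential in $d$, but its density is unbounded as $N\to\infty$.

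Our aim is to show that their method nevertheless closes the exponential gap in all of these problems. Throughout the paper, $C$ denotes an absolute constant and the constants implied by $O(\cdot)$ and $\Theta(\cdot)$ are absolute. The notation $o(1)$ refers to a limit in which $d$, or $r$, is fixed.

\begin{theorem}\label{T:abelian}
Let $d\ge3$ and let $N$ be sufficiently large in terms of $d$. Then every abelian group of order $N$ has a basis $S$ of order $d$ with
\[ |S|^d\le Cd^4\cdot d!N. \]
\end{theorem}

Let $c_{\mathrm{ab}}(d)$ be the infimum of the constants $c$ such that every sufficiently large abelian group $G$ has a basis of order $d$ and size at most $c|G|^{1/d}$. Theorem~\ref{T:abelian}, inequality~\eqref{eq:count} and Stirling's formula give
\[ c_{\mathrm{ab}}(d)=\frac d\e+\Theta(\log d). \]

For cyclic groups and for intervals we can reduce the density further.

\begin{theorem}\label{T:cyclic}
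Let $d\ge3$ and let $N$ be sufficiently large in terms of $d$. Then there is a set $S$ with $|S|^d\le Cd\log d\cdot d!N$ of each of the following kinds:
\begin{itemize}
\item[(a)] a basis of order $d$ of $\Z_N$ satisfying $S=-S$;
\item[(b)] a set of non-negative integers such that each of $0,1,\ldots,N$ is a sum of $d$ elements of $S$.
\end{itemize}
\end{theorem}

Taking $N=\lfloor k^d/(Cd\log d\cdot d!)\rfloor$ and then enlarging $C$, we obtain the following.

\begin{corollary}\label{C:stamps}
Let $d\ge3$ and let $k$ be sufficiently large in terms of $d$. Then both $n(d,k)$ and $m(d,k)$ lie between
\[ \frac{1}{Cd\log d}\cdot\frac{k^d}{d!}\qquad\text{and}\qquad(1+o(1))\frac{k^d}{d!}. \]
\end{corollary}

Thus, in both problems, the best constant $c$ in the bound $(ck/d)^d$ tends to $\e$ as $d\to\infty$. For codes, we match the order of magnitude of the bound of~\cite{KSV} with linear codes.

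\begin{theorem}\label{T:codes}
Let $r\ge2$ and let $q$ be a prime power. For every sufficiently large $m$, there is a linear code over $\F_q$ of codimension $m$ with covering radius at most $r$ and density at most $Cr\log(qr)$. For $q=2$, there are linear codes of every sufficiently large length with these bounds on the radius and the density. In particular, $f(r)=O(r\log r)$.
\end{theorem}

Our last result answers Rohrbach's question for all groups.

\begin{theorem}\label{T:all}
Let $d\ge2$ and let $G$ be any group of order $N$. Then $G=A_1\cdots A_d$ for some sets $A_i$ with $|A_i|\le CN^{1/d}$. In particular, $G$ has a basis of order $d$ and size at most $CdN^{1/d}$.
\end{theorem}

By \eqref{eq:count}, this is best possible apart from the value of $C$. Unlike the other results, Theorem~\ref{T:all} has a deterministic proof, and it depends on the classification of the finite simple groups. We do not know whether the constant $(1/\e+\varepsilon)d$ suffices for all groups when $d$ is large. We also do not decide whether the optimal densities above are bounded. In particular, Green's question of whether $f(r)\to\infty$ remains open.

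Let us explain where the factor $d\log d$ comes from. The logarithm in the random threshold pays for a union bound over the elements of the group. We therefore use randomness only in a quotient $A=G/H$ whose order depends on $d$ alone. In $A$ we take a random set, called the seed, which represents every element using summands with distinct labels. We then replace each element of the seed by a subset of the corresponding coset of $H$. In the model case $H=\F_Q^d$, this subset is a line whose direction is given by the label, and any $d$ of the directions are linearly independent. The second step multiplies the size of the set by $Q$ and the order of the group by $Q^d$, so it preserves the density. The final density is thus $O(\log|A|)$, and we can take $|A|=d^{O(d)}$.

The construction of the seed follows~\cite{CMS}. As in that paper, we attach to each target the hypergraph of its signed representations, count intersecting edges by counting free variables, and apply Janson's inequality. The estimates in~\cite{CMS} require $\log|A|$ to be at least of order $d^2\log d$, so we redo the count in the form that we need. The lifting by lines is, for codes, Davydov's concatenating construction~\cite{Dav,DGMP}, and a close relative of it for cyclic groups is the direct product construction of~\cite{BEL}. What we add is the random labelled seed, together with a version of the lifting which works in every abelian group. In the proof of Theorem~\ref{T:all}, the idea of distributing a chain of subgroups among the factors comes from~\cite{KL2}. Parabolic subgroups have been used for related factorisations in work on logarithmic signatures, such as~\cite{SSM}.

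The paper is organised as follows. Section~2 lists the results that we quote. In Section~3 we study the representation hypergraphs and construct seeds, and in Section~4 we construct the families of sets used for lifting. Theorems~\ref{T:cyclic} and~\ref{T:codes} are proved in Section~5, and Theorem~\ref{T:abelian} in Section~6. Section~7 contains the proof of Theorem~\ref{T:all} and does not depend on Sections~3--6.

\section{Main Tools}

Logarithms are natural unless a base is shown. We write $[M]=\{1,\ldots,M\}$. Abelian groups are written additively, and $rB$ is the set of sums of $r$ elements of $B$.

\subsection{Probabilistic Tools}

Both inequalities below can be found in~\cite{AS}.

\begin{theorem}[Chebyshev's Inequality]
If $X$ has finite variance and $t>0$, then $\Pr(|X-\mathbb EX|\ge t)\le\Var(X)/t^2$.
\end{theorem}

\begin{theorem}[Janson's Inequality]
Let $(F_i)_{i\in I}$ be a finite family of subsets, not necessarily distinct, of a finite set $\Omega$. Let $R$ contain each element of $\Omega$ independently with probability $p$. Put
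\[ \mu=\sum_ip^{|F_i|}\qquad\text{and}\qquad\Delta=\sum_{i\ne j,\ F_i\cap F_j\ne\emptyset}p^{|F_i\cup F_j|}, \]
where the second sum is over ordered pairs. Then the probability that $R$ contains none of the $F_i$ is at most $\exp(-\mu+\Delta/2)$.
\end{theorem}

\subsection{Group Theoretic Tools}

These are needed only in Section~7. By the classification, all but finitely many finite simple groups are cyclic, alternating, or groups of Lie type with a split $BN$-pair. For the last family we use the Bruhat decomposition; see~\cite[Chapters~8 and~13]{Carter1} and~\cite[Chapter~2]{Carter2}.

\begin{theorem}\label{T:Bruhat}
Let $G$ be a finite simple group of Lie type with a split $BN$-pair, and let $s_1,\ldots,s_l$ be the simple reflections of its Weyl group $\mathcal W$. Then the Borel subgroup $B$ is solvable. There are non-trivial subgroups $U_1,\ldots,U_l$ of prime power order and elements $n_1,\ldots,n_l\in G$ such that, for every reduced word $w=s_{i_1}\cdots s_{i_t}$,
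\[ BwB=U_{i_1}n_{i_1}\cdots U_{i_t}n_{i_t}B\qquad\text{and}\qquad q_w:=|BwB|/|B|=|U_{i_1}|\cdots|U_{i_t}|. \]
Put $\mathcal W_k=\langle s_1,\ldots,s_k\rangle$ and $P_k=B\mathcal W_kB$. Then $B=P_0<P_1<\cdots<P_l=G$ is a chain of subgroups. If $D_k$ is the set of shortest representatives of the left cosets of $\mathcal W_{k-1}$ in $\mathcal W_k$, then
\[ P_k=\bigcup_{w\in D_k}BwP_{k-1}\qquad\text{and}\qquad|P_k:P_{k-1}|=\sum_{w\in D_k}q_w. \]
\end{theorem}

\begin{lemma}\label{L:words}
There is an absolute constant $b$ with the following property. In Theorem~\ref{T:Bruhat}, the simple reflections can be numbered so that, for each $k$, the elements of $D_k$ are precisely those represented by the suffixes of some list of at most $b$ reduced words.
\end{lemma}

\begin{proof}
For the classical types, this is the usual description of the coset representatives; see~\cite[Chapter~2]{GP}. In type $A$ we use the word $s_1s_2\cdots s_k$. In type $B$, with $s_1s_2$ of order $4$, we use $s_k\cdots s_2s_1s_2\cdots s_k$. In type $D$, with $s_1$ and $s_2$ at the fork, we use $s_k$ for $k\le2$, and the two words
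\[ s_k\cdots s_3s_1s_2s_3\cdots s_k\qquad\text{and}\qquad s_k\cdots s_3s_2s_1s_3\cdots s_k \]
for $k\ge3$. The other Weyl groups which occur have bounded order, and for these we use one word for each element of $D_k$.
\end{proof}

\subsection{Other Tools}

We use Bertrand's postulate, and the fact that the ratio of consecutive primes tends to $1$. The following estimate shows that reserving one summand for a special purpose costs little.

\begin{lemma}\label{L:beta}
Let $r\ge2$, $\theta\ge1$ and $\beta=(\theta\, r!)^{1/r}$. Then $(\beta+1)^{r+1}\le16\,\theta^{1+1/r}(r+1)!$.
\end{lemma}

\begin{proof}
Since $r/\e\le(r!)^{1/r}\le r$, we have $(1+1/\beta)^r\le\e^{\e}<16$ and $\beta+1\le\theta^{1/r}(r+1)$. Now use $(\beta+1)^{r+1}=\beta^r(1+1/\beta)^r(\beta+1)$.
\end{proof}

\section{The representation hypergraphs and random seeds}

From now until the end of Section~6, $r\ge2$ is an integer and $M=2r^2$.

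Let $A$ be an abelian group of order $a$. We consider a set $E$ of multipliers and a set $W\subseteq A$ of shifts, in one of two settings:
\begin{itemize}
\item[(i)] $E=\{1\}$, and $W$ is any non-empty subset of $A$;
\item[(ii)] $A$ is a vector space over a finite field $\F$, $E$ is a subgroup of $\F^\times$, and $W=\{0\}$.
\end{itemize}
Write $\nu=|E|$ and $w=|W|$. The second coordinate of a pair $(g,j)\in A\times[M]$ is called its \emph{label}.

A \emph{representation} of $x\in A$ consists of pairs $(g_1,j_1),\ldots,(g_r,j_r)\in A\times[M]$ with $j_1<\cdots<j_r$, together with multipliers $\varepsilon_1,\ldots,\varepsilon_r\in E$, such that
\begin{equation}\label{eq:rep}
x-(\varepsilon_1g_1+\cdots+\varepsilon_rg_r)\in W.
\end{equation}
Let $\Gamma_x$ be the hypergraph on $A\times[M]$ which has one edge $\{(g_1,j_1),\ldots,(g_r,j_r)\}$ for each representation of $x$. Different edges may have the same vertices. These hypergraphs are labelled versions of the diameter-$d$ graphs of~\cite{CMS}. A set $R\subseteq A\times[M]$ is a \emph{seed} if it contains an edge of $\Gamma_x$ for every $x\in A$.

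We need three observations.
\begin{itemize}
\item[(O1)] The hypergraph $\Gamma_x$ has exactly $\binom Mr\nu^rwa^{r-1}$ edges.

Indeed, once the labels, the multipliers and $g_1,\ldots,g_{r-1}$ have been chosen, exactly $w$ values of $g_r$ satisfy \eqref{eq:rep}.

\item[(O2)] For $1\le i\le r-1$, each edge of $\Gamma_x$ shares exactly $i$ vertices with at most
\[ \binom ri\binom M{r-i}\nu^rwa^{r-i-1} \]
other edges.

To see this, choose the shared vertices, the remaining labels, all the multipliers, and all but one of the remaining group elements. There are $w$ choices for the last element.

\item[(O3)] In setting (i), distinct edges of $\Gamma_x$ have distinct vertex sets. In setting (ii), if $x\ne0$, then at most $\binom Mr\nu^{2r}a^{r-2}$ ordered pairs of distinct edges have the same vertex set.

The first claim is clear. For the second, such a pair has two different vectors of multipliers $\varepsilon,\varepsilon'\in\F^r$. If $\varepsilon'=c\varepsilon$, then $x=cx$ with $c\ne1$, which is impossible. So the two vectors are linearly independent, and the corresponding equations have exactly $a^{r-2}$ common solutions $(g_1,\ldots,g_r)$.
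\end{itemize}

\begin{lemma}\label{L:seed}
In either setting, suppose that $a\ge16$ and
\begin{equation}\label{eq:large}
(a/w)^{1/r}\ge16\nu r^2\log a.
\end{equation}
Then there is a seed $R$ with
\[ (\nu|R|)^rw\le30\,r!\,a\log a. \]
If $w=1$, then \eqref{eq:large} holds whenever $a\ge(16\nu r^3)^{2r}$.
\end{lemma}

\begin{proof}
Put $\lambda=4\log a$ and define $s>0$ by $(\nu s)^rw=\lambda\,r!\,a$. By \eqref{eq:large}, we have $s\ge4\lambda r^2$. We also have $s\le r\sqrt{\lambda a}\le2ra$, so $p=s/(aM)$ is at most $1$. Let $R_0$ contain each element of $A\times[M]$ independently with probability $p$.

Fix $x\in A$, where $x\ne0$ in setting (ii). We apply Janson's inequality to the edges of $\Gamma_x$. By (O1),
\[ \mu=\binom Mr\nu^rwa^{r-1}p^r=\lambda\prod_{i=0}^{r-1}\Bigl(1-\frac iM\Bigr)\ge\lambda\Bigl(1-\frac{r^2}{2M}\Bigr)=3\log a. \]
By (O2), the pairs of edges which share exactly $i$ vertices, where $1\le i\le r-1$, contribute to $\Delta$ at most
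\[ \mu\binom ri\frac{M^{r-i}}{(r-i)!}\,\nu^rwa^{r-i-1}p^{r-i}
=\mu\lambda\binom ri\frac{r!}{(r-i)!\,s^i}\le\mu\lambda\Bigl(\frac{r^2}s\Bigr)^i. \]
The sum of these bounds is at most $2\mu\lambda r^2/s\le\mu/2$. By (O3), the pairs which share all their vertices contribute at most $\mu\nu^r/a$, and this is at most $\mu/2$ by \eqref{eq:large}. Hence $\Delta\le\mu$, and the probability that $R_0$ contains no edge of $\Gamma_x$ is at most $\exp(-\mu/2)\le a^{-3/2}$. The probability that this happens for at least one of the elements $x$ under consideration is at most $a^{-1/2}\le1/4$.

The size of $R_0$ has mean $s$ and variance at most $s$. By Chebyshev's inequality, it exceeds $s+s/r$ with probability at most $r^2/s\le1/4$. Fix an outcome for which neither of these two events occurs, and put
\[ R=R_0\cup\{(0,1),\ldots,(0,r)\}. \]
In setting (ii) the added pairs form an edge of $\Gamma_0$, so $R$ is a seed in both settings. Since $r\le s/r$, we have $|R|\le(1+2/r)s$, and therefore
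\[ (\nu|R|)^rw\le\e^2\lambda\,r!\,a\le30\,r!\,a\log a. \]

For the last statement, put $y=a^{1/r}$. Then $y/\log y\ge\sqrt y\ge16\nu r^3$, which gives \eqref{eq:large}.
\end{proof}

\section{Frames in abelian groups}

A \emph{frame} in a finite abelian group $H$ is a family of subsets $L_1,\ldots,L_M,T$ such that
\[ L_{j_1}+\cdots+L_{j_r}+T=H \]
whenever $j_1,\ldots,j_r\in[M]$ are distinct. It has \emph{type} $(\ell,t)$, where $\ell$ and $t$ are real numbers, if $|L_j|\le\ell$ for every $j$ and $|T|\le t$. Necessarily $\ell^rt\ge|H|$, and we want frames for which this is nearly an equality. There are three basic constructions.
\begin{itemize}
\item[(F1)] Every $H$ has a frame of type $(1,|H|)$, given by $L_j=\{0\}$ and $T=H$.

\item[(F2)] If $Q\ge M$ is a prime power, then $\F_Q^r$ has a frame of type $(Q,1)$ in which each $L_j$ is an $\F_Q$-subspace and $T=\{0\}$.

Choose distinct $\xi_1,\ldots,\xi_M\in\F_Q$ and let $L_j$ be spanned by $(1,\xi_j,\ldots,\xi_j^{r-1})$. Any $r$ of these vectors form an invertible Vandermonde matrix.

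\item[(F3)] If a subgroup $H_1$ of $H$ has a frame of type $(\ell_1,t_1)$ and $H/H_1$ has a frame of type $(\ell_2,t_2)$, then $H$ has a frame of type $(\ell_1\ell_2,t_1t_2)$.

Lift each set of the second frame to a subset of $H$ of the same size, and add to it the corresponding set of the first frame. To represent an element of $H$, first represent its image in $H/H_1$ and then represent the remainder in $H_1$.
\end{itemize}

Only (F2) is needed in Section~5. For general abelian groups, we put
\[ \rho=r\lceil\log_2M\rceil,\qquad u_0=2\rho r^2,\qquad K_1=2Mu_0,\qquad K=K_1^{2\rho}. \]
Note that $\log K=O(r\log^2r)$ and $\sqrt K\ge K_1\ge64r^3$. We start with cyclic groups, where the set $T$ absorbs the carries.

\begin{lemma}\label{L:cyclicframe}
If $1\le\ell_0\le n^{1/r}$, then $\Z_n$ has a frame of some type $(\ell,t)$ with $\ell_0/K_1\le\ell\le\ell_0$ and $\ell^rt\le\e^{1/(2\rho)}n$.
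\end{lemma}

\begin{proof}
If $\ell_0<K_1$, use (F1). Otherwise, choose a prime $q$ with $\ell_0/(2u_0)\le q\le\ell_0/u_0$. Then $q\ge M$ and $n^{1/r}/q\ge u_0$. Put $u=\lceil n^{1/r}/q\rceil$. The homomorphism $\pi\colon\Z^r\to\Z_n$ given by $\pi(y)=\sum_iy_i(qu)^{i-1}$ maps the box $\{0,\ldots,qu-1\}^r$ onto $\Z_n$.

Take the frame (F2) in $\F_q^r$ and regard its sets $L_j$ as subsets of $\{0,\ldots,q-1\}^r$. Given distinct $j_1,\ldots,j_r$, every point of the box can be written as $v_1+\cdots+v_r+qz$ with $v_i\in L_{j_i}$ and $z\in\Z^r$. Each coordinate of $z$ lies strictly between $-r$ and $u$. So the sets $\pi(L_j)$, together with
\[ T=\{\pi(qz):z\in\Z^r,\ -r<z_i<u\text{ for all }i\}, \]
form a frame of type $(q,t)$ with $t=(u+r-1)^r$. Finally,
\[ q^rt\le(n^{1/r}+qr)^r\le n(1+r/u_0)^r\le\e^{1/(2\rho)}n.\qedhere \]
\end{proof}

\begin{lemma}\label{L:frame}
Let $H$ be a finite abelian group and let $1\le\ell_0\le|H|^{1/r}$. Then $H$ has a frame of type $(\ell,3|H|/\ell^r)$ for some $\ell$ with $\ell_0/K\le\ell\le\ell_0$.
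\end{lemma}

\begin{proof}
For a prime $p$, let $Q_p$ be the least power of $p$ which is at least $M$, and call the additive group of $\F_{Q_p}^r$ a \emph{block}. A block is elementary abelian of rank at most $\rho$. Starting from $H$, keep factoring out subgroups isomorphic to blocks for as long as possible. The final quotient has $p$-rank less than $\rho$ for every $p$, so it is a direct sum of at most $\rho$ cyclic groups. Hence $H$ has a chain of subgroups whose factors $H_1,H_2,\ldots$ are blocks, apart from at most $\rho$ cyclic groups.

Choosing the factors greedily, write $\ell_0=\ell_1\ell_2\cdots$ with $1\le\ell_i\le|H_i|^{1/r}$, in such a way that $\ell_i\in\{1,|H_i|^{1/r}\}$ for all but at most one $i$. If the exceptional $H_i$ is a block, refine it into at most $\rho$ cyclic factors and distribute $\ell_i$ among them in the same way.

Each remaining block $H_i$ has a frame of type $(\ell_i,|H_i|/\ell_i^r)$, by (F1) or (F2). Apply Lemma~\ref{L:cyclicframe} to each of the at most $2\rho$ cyclic factors, and combine all these frames by (F3). The result has a type $(\ell,t)$ with $\ell_0/K\le\ell\le\ell_0$ and $\ell^rt\le\e|H|$.
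\end{proof}

\section{Proofs of Theorems~\ref{T:cyclic} and~\ref{T:codes}}

We begin with codes, where there are no carries.

\begin{proof}[Proof of Theorem~\ref{T:codes}]
Let $m_0$ be the least integer with $m_0\equiv m\pmod r$ and $q^{m_0}\ge(16qr^3)^{2r}$. Put $A=\F_q^{m_0}$ and $a=|A|$. Then $a\le q^r(16qr^3)^{2r}$, so $\log a=O(r\log(qr))$. By Lemma~\ref{L:seed}, in setting (ii) with $E=\F_q^\times$, there is a seed $R$ with
\[ ((q-1)|R|)^r\le30\,r!\,a\log a. \]

Let $Q=q^{(m-m_0)/r}$, which is at least $M$ when $m$ is large. Identify $\F_q^m$ with $A\times\F_Q^r$ as a vector space over $\F_q$. Take the frame (F2) in $\F_Q^r$ and put
\[ S=\{(g,v):(g,j)\in R\text{ and }v\in L_j\text{ for some }j\}. \]
Given $(x,y)\in A\times\F_Q^r$, we can write $x=\sum_{i=1}^r\varepsilon_ig_i$, where the pairs $(g_i,j_i)\in R$ have distinct labels. We can then write $y=\sum_{i=1}^rv_i$ with $v_i\in L_{j_i}$. Thus
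\[ (x,y)=\sum_{i=1}^r\varepsilon_i\,(g_i,\varepsilon_i^{-1}v_i) \]
is a linear combination of $r$ elements of $S$.

It follows that the matrix whose columns are the elements of $S$ is the parity check matrix of a code of codimension $m$ and covering radius at most $r$. Its length $n\le|R|Q$ satisfies
\[ ((q-1)n)^r\le30\,r!\,q^m\log a\le\theta\,r!\,q^m, \]
where $\theta=O(r\log(qr))$ does not depend on $m$. As $m\to\infty$ we have $n\to\infty$, so the density is $(1+o(1))((q-1)n)^r/(r!\,q^m)\le(1+o(1))\theta$.

Now let $q=2$ and let a large length $n$ be given. Choose the largest $m$ with $\theta\,r!\,2^m\le n^r$, and append zero columns to the matrix above until it has $n$ columns. Since $n^r<2\theta\,r!\,2^m$, the resulting code has density at most $(2+o(1))\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cyclic}]
Put $r=d-1$, choose a prime $a$ between $(32r^3)^{2r}$ and $2(32r^3)^{2r}$, and let
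\[ \theta=30\log a=O(d\log d),\qquad\beta=(\theta\,r!)^{1/r}. \]
Since $\theta^{1/r}=O(1)$, Lemma~\ref{L:beta} gives $(\beta+1)^d=O(d\log d\cdot d!)$. So it is enough, in each part, to find a set of size at most $(\beta+1+o(1))N^{1/d}$.

By Lemma~\ref{L:seed}, in setting (ii) with $A=\F_a$ and $E=\{1,-1\}$, there is a seed $R$ with $2|R|\le\beta a^{1/r}$. Put $u=\lceil N^{1/d^2}\rceil$, and let $q$ be the least prime for which $N'=aq^ru^d$ exceeds $N$. Then $u$ and $q$ tend to infinity with $N$, and
\[ u^d=(1+o(1))N^{1/d},\qquad aq^r=(1+o(1))N^{r/d}. \]
Take the frame (F2) in $\F_q^r$ and put
\[ B_0=\{(\pm g,v):(g,j)\in R\text{ and }v\in L_j\text{ for some }j\}\subseteq\F_a\times\F_q^r. \]
Then $B_0=-B_0$ and $|B_0|\le2|R|q\le(\beta+o(1))N^{1/d}$. Using first the seed and then the frame, as in the previous proof, we see that $rB_0=\F_a\times\F_q^r$.

Write $m_0=a$ and $m_1=\cdots=m_r=q$, and define a homomorphism $\pi\colon\Z^d\to\Z$ by
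\[ \pi(y_0,\ldots,y_r)=\sum_{i=0}^ry_i\prod_{j<i}(m_ju). \]
It maps the box $Y=\{y\in\Z^d:0\le y_i<m_iu\text{ for all }i\}$ bijectively onto $\{0,\ldots,N'-1\}$.
\begin{itemize}
\item[(a)] Lift $B_0$ to a set $B\subseteq\Z^d$ by choosing $i$th coordinates of absolute value less than $m_i/2$. Since each $m_i$ is odd, the lift is unique and $B=-B$. Let
\[ T=\{(m_0z_0,\ldots,m_rz_r):z\in\Z^d,\ |z_i|\le(u+r)/2\text{ for all }i\}. \]
Every $y\in\Z^d$ with $|y_i|\le m_iu/2$ for all $i$ lies in $rB+T$. These points include a translate of $Y$, so their images under $\pi$ include $N'$ consecutive integers. Hence $\pi(B\cup T)$, reduced modulo $N$, is a symmetric basis of order $d$ of $\Z_N$. It has the required size because $|T|\le(u+r+1)^d=(1+o(1))N^{1/d}$.

\item[(b)] This time, lift $B_0$ to $B$ by choosing $i$th coordinates in $\{0,\ldots,m_i-1\}$, and let
\[ T=\{(m_0z_0,\ldots,m_rz_r):z\in\Z^d,\ -r<z_i<u\text{ for all }i\}. \]
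Then $Y\subseteq rB+T$ and $|T|=(1+o(1))N^{1/d}$. Every element of $\pi(B)$ lies in $[0,N'/u)$. So every integer in $[rN'/u,N]$ is the sum of $r$ elements of $\pi(B)$ and one non-negative element of $\pi(T)$. The smaller non-negative integers are sums of $d$ elements of
\[ D=\{ig^j:0\le i<g,\ 0\le j<d\},\qquad\text{where }g=\lceil(rN'/u)^{1/d}\rceil, \]
and $|D|\le dg=o(N^{1/d})$. We take $S$ to consist of the non-negative elements of $\pi(B)\cup\pi(T)\cup D$.\qedhere
\end{itemize}
\end{proof}

\section{Proof of Theorem~\ref{T:abelian}}

Put $r=d-1$ and, with $K$ as in Section~4, let
\[ a_1=K^{2r},\qquad\theta=360\,d\log a_1=O(d^3\log^2d),\qquad\beta=(\theta\,r!)^{1/r}. \]
We first treat groups which have a quotient of a convenient order. Lemma~\ref{L:frame} controls the size of $T$ only up to a factor $K^r$, and we use the shifts $W$ to correct this.

\begin{lemma}\label{L:quotient}
Let $G$ be an abelian group whose order $N$ is sufficiently large in terms of $d$. Suppose that $G$ has a quotient $A=G/H$ of order $a$, where $a_1\le a\le a_1^2$. Then $G=rB+Z$ for some sets $B$ and $Z$ with $|B|\le\beta N^{1/d}$ and $|Z|\le N^{1/d}/d$.
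\end{lemma}

\begin{proof}
Put $\tau=N^{1/d}/d$ and $\ell_0=K(3|H|/\tau)^{1/r}$. For large $N$ we have $3K^r\le\tau\le|H|$, so $1\le\ell_0\le|H|^{1/r}$. By Lemma~\ref{L:frame}, the group $H$ has a frame $L_1,\ldots,L_M,T$ of a type $(\ell,t)$ with
\[ \ell^rt=3|H|\qquad\text{and}\qquad\tau/K^r\le t\le\tau. \]
Let $w=\lfloor\tau/t\rfloor$, so that $1\le w\le K^r$ and $\tau/2\le wt\le\tau$. Choose any $W\subseteq A$ of size $w$. Condition \eqref{eq:large} holds with $\nu=1$, because
\[ (a/w)^{1/r}\ge K\ge64r^3\sqrt K\ge64r^3\log K\ge16r^2\log a. \]
So Lemma~\ref{L:seed}, in setting (i), gives a seed $R$ with $|R|^rw\le60\,r!\,a\log a_1$.

For each $g\in A$ fix a preimage $\tilde g\in G$, and put
\[ B=\bigcup_{(g,j)\in R}(\tilde g+L_j),\qquad Z=\bigcup_{z\in W}(\tilde z+T). \]
Let $x\in G$. Since $R$ is a seed, there are $z\in W$ and pairs $(g_i,j_i)\in R$ with distinct labels such that
\[ x-\tilde z-\tilde g_1-\cdots-\tilde g_r\in H=L_{j_1}+\cdots+L_{j_r}+T. \]
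Hence $x\in rB+Z$. Finally, $|Z|\le wt\le\tau$ and
\[ |B|^r\le|R|^r\ell^r\le\frac{180\,r!\,N\log a_1}{wt}\le\frac{360\,r!\,N\log a_1}{\tau}=\beta^rN^{r/d}.\qedhere \]
\end{proof}

Now let $G$ be any abelian group of sufficiently large order $N$. By Lemma~\ref{L:beta}, we have $(\beta+1)^d=O(d^4\cdot d!)$. So it is enough to find a basis of order $d$ and size at most $(\beta+1)(2N)^{1/d}$.

Suppose first that every prime factor of $N$ is at most $a_1$. Going down a composition series, we find a subgroup whose index lies between $a_1$ and $a_1^2$. Then Lemma~\ref{L:quotient} applies, and $B\cup Z$ is the required basis.

Otherwise, $G=\Z_n\times G_1$ for some $n>a_1$. Choose a multiple $n'$ of $a_1$ with $n\le n'\le2n$. The group $G'=\Z_{n'}\times G_1$ has order between $N$ and $2N$, and it has a quotient of order $a_1$. So Lemma~\ref{L:quotient} gives sets $B$ and $Z$ with $G'=rB+Z$. Regard them as subsets of $\Z\times G_1$, with first coordinates in $\{0,\ldots,n'-1\}$. A sum of $d$ such coordinates lies in $[0,dn')$. Therefore
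\[ \{0,\ldots,n-1\}\times G_1\subseteq rB+Z',\qquad\text{where }Z'=\bigcup_{j=0}^{d-1}\bigl(Z-(jn',0)\bigr). \]
The image of $B\cup Z'$ in $G$ is a basis of order $d$, and its size is at most $|B|+d|Z|\le(\beta+1)(2N)^{1/d}$. This completes the proof.

\section{Proof of Theorem~\ref{T:all}}

Let $c,w\ge1$ be real numbers. We say that a subset $X$ of a group is \emph{$c$-splittable with weight $w$} if the following holds. For every $d\ge1$ and all real $a_1,\ldots,a_d\ge1$ with product $w$, there are subsets $A_1,\ldots,A_d$ of the group such that $X\subseteq A_1\cdots A_d$ and $|A_i|\le ca_i$ for each $i$. The weight of a finite group will always be its order. Theorem~\ref{T:all} follows once we show that every finite group is $C$-splittable.

We record some simple properties.
\begin{itemize}
\item[(S1)] The set $\{1,g,\ldots,g^{n-1}\}$ is $2$-splittable with weight $n$. To see this, write the exponents in the mixed radix $\lceil a_1\rceil,\ldots,\lceil a_d\rceil$.
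\item[(S2)] A $c$-splittable set remains so if we translate it, pass to a subset, or increase its weight.
\item[(S3)] For a common weight, the union of a $c$-splittable set and a $c'$-splittable set is $(c+c')$-splittable. A set with at most $c$ elements is $c$-splittable with any weight.
\end{itemize}

The point of the next lemma is that its constants do not depend on the number of factors.

\begin{lemma}\label{L:product}
For $1\le j\le t$, let $X_j$ be $c$-splittable with weight $w_j\ge\max\{2,|X_j|\}$. Put $w=w_1\cdots w_t$. Then
\begin{itemize}
\item[(a)] $X_1\cdots X_t$ is $c^2$-splittable with weight $w$;
\item[(b)] $\{1\}\cup\bigcup_{j=1}^tX_jX_{j+1}\cdots X_t$ is $4c^2$-splittable with weight $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a_1\cdots a_d=w$. Divide $[0,\log w]$ into consecutive intervals $I_1,\ldots,I_d$ of lengths $\log a_i$, and also into consecutive intervals $J_1,\ldots,J_t$ of lengths $\log w_j$. Let $a_{ij}$ be the exponential of the length of $I_i\cap J_j$. Then $\prod_ja_{ij}=a_i$ and $\prod_ia_{ij}=w_j$.

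For each $j$ we choose sets $A_{ij}$ with $X_j\subseteq A_{1j}\cdots A_{dj}$. Put $A_{ij}=\{1\}$ whenever $a_{ij}=1$. If only one $i$ has $a_{ij}>1$, put $A_{ij}=X_j$ for this $i$, so that $|A_{ij}|\le a_{ij}$. Otherwise, split $X_j$ according to the numbers $a_{ij}>1$, so that $|A_{ij}|\le ca_{ij}$. For fixed $i$, the factor $c$ is needed for at most two values of $j$, because $J_j$ must then contain an endpoint of $I_i$ in its interior.

If $a_{ij}>1$ and $a_{i'j'}>1$ with $i<i'$, then $j\le j'$. So the non-trivial sets $A_{ij}$ occur in the same order whether we sort them first by $i$ or first by $j$. Consequently, for every $j$,
\[ X_j\cdots X_t\subseteq\prod_{i=1}^d(A_{ij}A_{i,j+1}\cdots A_{it}). \]
For (a), take $A_i=A_{i1}\cdots A_{it}$, which has at most $c^2a_i$ elements.

For (b), take $A_i=\{1\}\cup\bigcup_jA_{ij}\cdots A_{it}$. In this union we need only the indices $j_1<\cdots<j_s$ for which $a_{ij}>1$. For $1<k<s$ we have $a_{ij_k}=w_{j_k}\ge2$. Hence the product starting at $j_1$ has at most $c^2a_i$ elements, and for $k\ge2$ the product starting at $j_k$ has at most $2^{2-k}c^2a_i$ elements. Thus $|A_i|\le1+3c^2a_i\le4c^2a_i$.
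\end{proof}

\begin{lemma}\label{L:simple}
There is an absolute constant $c_0$ such that every finite simple group is $c_0$-splittable.
\end{lemma}

\begin{proof}
A composition series expresses a solvable group as a product of sets as in (S1), whose weights multiply to the order of the group. So every solvable group is $4$-splittable, by Lemma~\ref{L:product}(a). This covers the cyclic groups.

Next we choose, for each $k\ge3$, a left transversal $X_k$ of $\Alt(k-1)$ in $\Alt(k)$. If $k$ is odd, we take the powers of a $k$-cycle. If $k$ is even, we take $\{1\}\cup\langle g\rangle\sigma$, where $g$ is a $(k-1)$-cycle fixing $k$ and $\sigma$ is an even permutation with $\sigma(k)=1$. In both cases $X_k$ is $3$-splittable with weight $k$. Hence $\Alt(n)=X_n\cdots X_3$ is $9$-splittable.

Now let $G$ be of Lie type, and use the notation of Theorem~\ref{T:Bruhat} and Lemma~\ref{L:words}. Each $U_i$ is solvable and non-trivial, so $U_in_i$ is $4$-splittable with weight $|U_i|\ge2$. Fix $k$, and let $w=s_{i_1}\cdots s_{i_t}$ be one of the at most $b$ words given by Lemma~\ref{L:words}. By Lemma~\ref{L:product}(b), the set
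\[ \{1\}\cup\bigcup_{j=1}^tU_{i_j}n_{i_j}\cdots U_{i_t}n_{i_t} \]
is $64$-splittable with weight $q_w\le|P_k:P_{k-1}|$. By Theorem~\ref{T:Bruhat}, the union of these at most $b$ sets meets every left coset of $P_{k-1}$ in $P_k$. So it contains a left transversal $X_k$, and by (S2) and (S3) this transversal is $64b$-splittable with weight $|P_k:P_{k-1}|$. Since $G=X_l\cdots X_1B$ and $B$ is solvable, Lemma~\ref{L:product}(a) shows that $G$ is $(64b)^2$-splittable.

The finitely many remaining simple groups are covered by (S3).
\end{proof}

Finally, let $G$ be any non-trivial group of order $N$, with composition series $G=G_0>G_1>\cdots>G_t=1$. Put $w_j=|G_{j-1}:G_j|$, and let $a_1,\ldots,a_d\ge1$ have product $N$. Define the numbers $a_{ij}$ as in the proof of Lemma~\ref{L:product}. Using Lemma~\ref{L:simple}, choose the sets $A_{ij}$ of that proof inside the simple group $G_{j-1}/G_j$, and lift them to subsets of $G_{j-1}$ of the same sizes, lifting the identity to the identity.

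The product $A_{1j}\cdots A_{dj}$ of the lifts contains a transversal $X_j$ of $G_j$ in $G_{j-1}$, and $G=X_1\cdots X_t$. The reordering in the proof of Lemma~\ref{L:product} now gives $G=A_1\cdots A_d$, where $A_i=A_{i1}\cdots A_{it}$ has at most $c_0^2a_i$ elements. Taking $a_1=\cdots=a_d=N^{1/d}$ proves Theorem~\ref{T:all}, with $A_1\cup\cdots\cup A_d$ as the basis.

\end{document}
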